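\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Hsf}{\mathsf{H}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
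\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\mL}{\mathfrak{m}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Linear hyperbolic groups without Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{(relatively) Anosov representations, word-hyperbolic groups, geometrically finite groups, superrigidity}
\subjclass[2020]{Primary 22E40; Secondary 20F67, 20H10, 37D30}

\begin{abstract}
We construct word-hyperbolic groups of integer matrices which have no Anosov representation into any semisimple Lie group, even after passing to a subgroup of finite index. The first example is a geometrically finite subgroup of $\Sp(35,1)$. It is relatively Anosov, but none of its linear representations is a quasi-isometric embedding. The second example is quasi-isometrically embedded in a special linear group.
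\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Anosov representations of Labourie~\cite{Lab} and Guichard--Wienhard~\cite{GW} play the role of convex cocompact representations in higher rank. They are quasi-isometric embeddings, and the groups on which they are defined are word-hyperbolic. Many hyperbolic groups are known to occur. They include all cubulated hyperbolic groups, by Douba--Fl\'echelles--Weisman--Zhu~\cite{DFWZ}, and some groups with no discrete embedding in rank one, by Douba--Tsouvalas~\cite{DT}.

Not every hyperbolic group occurs. M.~Kapovich~\cite{Kap} and Canary--Stover--Tsouvalas~\cite{CST} used superrigidity in $\Sp(n,1)$ to produce hyperbolic groups all of whose linear representations have infinite kernel. As far as we know, this failure of linearity was the only known obstruction. It leaves the following question, for which see~\cite{Can} and the discussions in~\cite{TT,DFWZ}.

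\begin{question}\label{q:main}
Does every linear word-hyperbolic group admit an Anosov representation?
\end{question}

The closest earlier result is due to Tholozan--Tsouvalas~\cite{TT}, who found linear hyperbolic groups with no discrete faithful representation in rank one. In this paper we show that the answer to Question~\ref{q:main} is no. It remains no for groups of integer matrices, for geometrically finite groups in rank one, and for quasi-isometrically embedded groups.

\subsection{A cusp which cannot be opened}

A hyperbolic group can have a representation which is Anosov only relative to some cyclic subgroups. The holonomy of a cusped hyperbolic surface is an example, and in that case the cusps can be opened by a deformation. Our first group has a cusp which no change of representation removes.

\begin{theorem}[see Sections~\ref{sec:geometry} and~\ref{sec:proofs}]\label{thm:A}
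There is a torsion-free word-hyperbolic group $\Gamma_A \leq \SL(288,\Zb)$ such that:
\begin{enumerate}
\item $\Gamma_A$ is isomorphic to a geometrically finite subgroup of $\Sp(35,1)$ whose maximal parabolic subgroups are infinite cyclic.
\item If $\Gamma' \leq \Gamma_A$ has finite index and $d \geq 2$, then no representation $\Gamma' \to \SL(d,\Cb)$ is a quasi-isometric embedding. In particular, $\Gamma'$ has no Anosov representation.
\end{enumerate}
\end{theorem}

In rank one, geometrically finite groups are the same as relatively Anosov groups~\cite{KL}. So a hyperbolic group with a relatively Anosov representation need not have an Anosov one.

\subsection{An undistorted example}

There are well-known quasi-isometric embeddings of free groups which are not Anosov, see~\cite{GGKW,Tso}. Of course those groups have other representations which are Anosov. Our second result separates the two properties at the level of abstract groups.

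\begin{theorem}[see Sections~\ref{sec:geometry} and~\ref{sec:proofs}]\label{thm:B}
There is a torsion-free word-hyperbolic group $\Gamma_B \leq \SL(432,\Zb)$ such that:
\begin{enumerate}
\item The inclusion $\Gamma_B \to \SL(432,\Rb)$ is a quasi-isometric embedding.
\item No finite-index subgroup of $\Gamma_B$ has an Anosov representation into any semisimple Lie group.
\end{enumerate}
\end{theorem}

\begin{remark}
We have not tried to minimize the dimensions. Both groups contain lattices in quaternionic unitary groups, so the construction says nothing about hyperbolic subgroups of $\mathsf{SO}(n,1)$ or $\mathsf{SU}(n,1)$.
\end{remark}

\subsection{Outline of the paper and proofs}

\subsubsection{The strategy}
The distortion in Theorem~\ref{thm:A} echoes the theorem of Zhu--Zimmer that the orbits of a relatively Anosov representation reproduce the metric of a cusp space, and not the word metric~\cite[Th.\ 1.7]{ZZ}. Two ideas from their proof have analogues here. First, a peripheral subgroup is studied through an algebraic group containing it, which makes its singular values grow polynomially~\cite[Secs.\ 5 and 8]{ZZ}. Second, domination along a path is proved by treating the thick pieces and the cusp excursions separately and multiplying the estimates~\cite[Sec.\ 9]{ZZ}.

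The estimate we use to build the groups resembles the second idea, and the obstruction for $\Gamma_A$ resembles the first. The new point is to arrange that the same algebraic group controls a cusp in \emph{every} linear representation.

\subsubsection{The construction}
Both groups are generated by finitely many cocompact lattices in subgroups $\Sp(n,1)$ of a large unitary group $\Gsf$, together with one more element $\gamma$. For $\Gamma_A$ this element is unipotent. For $\Gamma_B$ it is diagonalizable with a repeated top eigenvalue.

Section~\ref{sec:config} describes the subspaces on which the lattices act. In Section~\ref{sec:separation} we choose the lattices so that certain double cosets are separated, and in Section~\ref{sec:products} we estimate the singular values of long products. Passing to deep finite-index subgroups in order to combine them goes back to Gitik~\cite{Git} and Baker--Cooper~\cite{BC}, and the product estimate is a version of the avalanche principle of Goldstein--Schlag~\cite{GoS}. In Section~\ref{sec:geometry} we deduce that the groups are hyperbolic and prove part (1) of both theorems.

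\subsubsection{The obstruction}
As in~\cite{CST,TT}, superrigidity turns a representation of the group into representations of several Lie algebras $\mathfrak{sp}(n,1)$. Our subspaces overlap so much that these glue to a representation of $\Gsf$, in the spirit of a Curtis--Tits presentation. This is done in Section~\ref{sec:rigidity}, and part (2) of both theorems follows in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
The singular values of a matrix are $\mu_1 \geq \mu_2 \geq \cdots$, and $\norm{\cdot}=\mu_1$. In a finitely generated group, $\abs{g}$ is the word length for some fixed finite generating set. We write $f \lesssim g$ when $f \leq Cg$ for some constant $C$.

\subsection{Anosov representations}
A representation $\rho$ of a finitely generated group $\Gamma$ into $\SL(d,\Cb)$ is a \emph{quasi-isometric embedding} if $\abs{g} \lesssim 1+\log\norm{\rho(g)}$. It is \emph{$\Psf_k$-Anosov} if $\abs{g} \lesssim 1+\log \frac{\mu_k}{\mu_{k+1}}(\rho(g))$.

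\begin{theorem}[\cite{KLP,BPS}]\label{thm:anosov}
If $\rho$ is $\Psf_k$-Anosov, then $\Gamma$ is word-hyperbolic and $\rho$ is Anosov in the sense of~\cite{Lab,GW}. In particular, there is a continuous injective map $\xi\colon \partial\Gamma \to \Gr_k(\Cb^d)$ such that: if $g \in \Gamma$ has infinite order and attracting fixed point $g^+$, then $\rho(g)$ is $\Psf_k$-proximal with attracting subspace $\xi(g^+)$.
\end{theorem}

A group with an Anosov representation into some semisimple Lie group also has one into some $\SL(d,\Rb)$, see~\cite[Prop.\ 4.3]{GW}. So it suffices to consider special linear groups.

\subsection{Hyperbolicity and geometric finiteness}
We need the following two results.

\begin{theorem}[\cite{BF,KM}]\label{thm:BF}
Suppose that $A$ and $B$ are word-hyperbolic and $\Delta$ is a common subgroup which is undistorted in both and malnormal in $A$. Then $A *_\Delta B$ is word-hyperbolic.
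\end{theorem}

\begin{theorem}[\cite{Bow}]\label{thm:bowditch}
Let $\Gamma$ be a non-elementary discrete group of isometries of a rank one symmetric space. The convex hull of its limit set lies in a bounded neighborhood of the union of the geodesics joining limit points. If $\epsilon>0$ is smaller than the Margulis constant and the $\epsilon$-thick part of the convex core is compact, then $\Gamma$ is geometrically finite.
\end{theorem}

\subsection{Quaternionic unitary groups}\label{sec:unitary}
Let $K:=\Qb(\sqrt2) \subset \Rb$. We call this embedding the \emph{first place} and the other real embedding the \emph{second place}. Let $D$ be the algebra of Hamilton quaternions with coefficients in $K$.

Suppose that $V$ is a right $D$-vector space with a non-degenerate Hermitian form, with the convention $\ip{xa,yb}=\bar a\ip{x,y}b$. For a subspace $Z$, let $Z^{(1)}$ and $Z^{(2)}$ denote its completions at the two places.

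If $Z$ is non-degenerate, let $\Gsf_Z$ be the group of isometries of $V$ which fix $Z^\perp$ pointwise, viewed as an algebraic group over $\Qb$. For $Z \neq 0$ it is connected, simply connected, and almost $\Qb$-simple. We have $\Gsf_Z(\Rb)=\Gsf_Z^{(1)} \times \Gsf_Z^{(2)}$, with one factor for each place. The Lie algebra $\gL_Z$ is the $\Qb$-span of the maps
$$
xy^*-yx^* \quad (x,y \in Z), \qquad \text{where } xy^*(v):=x\ip{y,v}.
$$
We put $\Gsf:=\Gsf_V$ and $\gL:=\gL_V$.

A subspace $Z$ of dimension $n+1 \geq 2$ is \emph{admissible} if $Z^{(1)}$ has signature $(n,1)$ and $Z^{(2)}$ is positive definite. Every subspace of $Z$ is then non-degenerate. The following facts can be found in~\cite[Chs.\ 4 and 7]{PR}:
\begin{itemize}
\item Every arithmetic subgroup of $\Gsf_Z(\Qb)$ is Zariski-dense in $\Gsf_Z$ and embeds as a cocompact lattice in $\Gsf_Z^{(1)} \cong \Sp(n,1)$.
\item (Strong approximation) $\Gsf_Z(\Qb)$ is dense in the finite adelic points of $\Gsf_Z$.
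\end{itemize}

Let $Y_Z$ be the space of negative lines in $Z^{(1)}$. It is a quaternionic hyperbolic space of curvature at most $-1$, where $\cosh \dist([e],[e'])=\abs{\ip{e,e'}}$ whenever $\ip{e,e}=\ip{e',e'}=-1$. Two closed convex subsets at positive distance have disjoint ideal boundaries. Hence their distance is attained, and any two bounded-radius neighborhoods of them have bounded intersection. Recall also that in signature $(n,1)$, orthogonal isotropic vectors are proportional.

\begin{theorem}[Corlette~\cite{Cor}, Gromov--Schoen~\cite{GS}]\label{thm:superrigid}
Suppose that $Z$ is admissible, $\dim Z \geq 3$, and $\Lambda \leq \Gsf_Z(\Qb)$ is arithmetic. Then every representation $\Lambda \to \GL(d,\Cb)$ agrees on a finite-index subgroup with an algebraic representation of $\Gsf_Z(\Cb)$.
\end{theorem}

This formulation is standard. Appendix~\ref{app} recalls how it follows from the usual statements.

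\section{A configuration of subspaces}\label{sec:config}

The two constructions run in parallel. We refer to them as Case A and Case B.

\subsection{The subspaces}
We first define a $D$-vector space $E$, an automorphism $\gamma$ of $E$, subspaces $P,R,X \subset E$, and an integer $s$.

\medskip
\noindent\textbf{Case A:} $E$ has basis $p_0,p_1,p_2,f_1$. Let $\gamma:=\exp(\nu)$, where $\nu p_2=p_1$, $\nu p_1=p_0$, and $\nu p_0=\nu f_1=0$. Let
$$
P:=\Span(p_0,p_1,p_2), \quad R:=0, \quad X:=\Span(p_2,\ p_1+f_1), \quad s:=2.
$$

\noindent\textbf{Case B:} $E$ has basis $p_\pm,r_\pm,f_1,f_2$. Let $\gamma$ multiply $p_\pm$ and $r_\pm$ by $(1+\sqrt2)^{\pm1}$ and fix $f_1,f_2$. Let $P:=\Span(p_+,p_-)$, $R:=\Span(r_+,r_-)$, and
$$
X:=\Span(p_++p_-+f_1,\ r_++r_-+f_2), \quad s:=3.
$$

In both cases let $N:=(\gamma-\id)E$, which contains $R$, and let $X_i:=\gamma^iX$ for $0 \leq i \leq s$. The plane $X$ meets $N$ trivially and contains no non-zero vector fixed by a non-trivial power of $\gamma$. Hence
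\begin{equation}\label{eq:planes}
X_i \cap N=0 \quad\text{and}\quad X_i \cap X_{i'}=0 \ \text{ for } i \neq i'.
\end{equation}
We also have
\begin{equation}\label{eq:sum}
E=X_0\oplus\dots\oplus X_{s-1}, \text{ and $X_s$ projects injectively to both $X_0$ and $X_1$.}
\end{equation}
In Case A this follows from~\eqref{eq:planes}. In Case B it follows from the Vandermonde determinant and the relation $\gamma^3=(1+2\sqrt2)(\gamma^2-\gamma)+\id$.

Let $V:=E^9$ and identify $E$ with the diagonal. Extend $\gamma$ to $V$ by the identity on $\{v : v_1+\dots+v_9=0\}$. Then $(\gamma-\id)V=N$. Moreover, $V=P\oplus R\oplus V'$, where $V'$ is spanned by the $f_i$ and the vectors with sum zero, and $\gamma$ is trivial on $V'$.

For $I \subset \{1,\dots,9\}$ and a subspace $Z \subset E$, let $Z^I \subset V$ consist of the vectors whose coordinates lie in $Z$ and vanish outside $I$. Let $B_i:=X_i^{\{1,\dots,9\}}$ and
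$$
\Ac:=\left\{E^I,\ X_i^I,\ B_i,\ X_i \ :\ 1 \leq \abs{I} \leq 4,\ 0 \leq i \leq s\right\}.
$$
The set $\Ac\cup\{0\}$ is closed under intersections. A \emph{block} is one of the subspaces $B_i$, $X_i$, or $E^I$ with $\abs{I}=4$. Given blocks $W,W'$ and $j \in \Zb$, define their \emph{common face} by
$$
F(W,j,W'):=\begin{cases}
W\cap W' & \text{if } j=0,\\
X_i & \text{if } W \subset B_i,\ W' \subset B_{i'},\ \text{and } j=i-i' \neq 0,\\
0 & \text{otherwise.}
\end{cases}
$$
This subspace $F$ lies in $W\cap\gamma^jW'$, and both $F$ and $\gamma^{-j}F$ belong to $\Ac\cup\{0\}$.

\subsection{The Hermitian form}
We now choose a form for which translates of blocks are uniformly transverse away from their common faces. Fix a norm $\abs{\cdot}$ on $V^{(1)}$.

\begin{proposition}\label{prop:form}
There exist a non-degenerate $\gamma$-invariant Hermitian form on $V$ and $c \in (0,1)$ such that:
\begin{enumerate}
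\item The signatures of $V^{(1)}$ and $E^{(1)}$ are $(35,1)$ and $(3,1)$ in Case A, and $(52,2)$ and $(4,2)$ in Case B.
\item Every $Z \in \Ac$ is admissible.
\item If $F(W,j,W')=0$, and $x \in W^{(1)}$ and $y \in W'^{(1)}$ are isotropic, then
$$
\abs{\ip{x,\gamma^jy}} \geq c\norm{\gamma^j}\abs{x}\abs{y}.
$$
\item If $Z=F(W,j,W') \neq 0$, and $w \in (W\cap Z^\perp)^{(1)}$ and $w' \in (\gamma^jW'\cap Z^\perp)^{(1)}$ satisfy $\ip{w,w}=\ip{w',w'}=1$, then $\abs{\ip{w,w'}} \leq 1-c$.
\end{enumerate}
\end{proposition}

The proof rests on the following lemma.

\begin{lemma}\label{lem:position}
Let $W,W'$ be blocks and $F:=F(W,j,W')$. Suppose that $x \in W^{(1)}$, $y \in W'^{(1)}$, and $x-\gamma^jy \in R^{(1)}$. Then either $x \in F^{(1)}$, or $F=0$ and a non-trivial power of $\gamma$ fixes $x$ modulo $R^{(1)}$.
\end{lemma}

\begin{proof}
We omit the superscripts. Since $R \subset N$ and $\gamma$ is trivial modulo $N$, we have $x-y=(n,\dots,n)$ for some $n \in N$.

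First suppose that $W \subset B_i$ and $W' \subset B_{i'}$ with $i \neq i'$. For any two coordinates $a,b$ we have $x_a-x_b=y_a-y_b \in X_i\cap X_{i'}=0$. So $x \in X_i$ and $y \in X_{i'}$, and therefore $x-\gamma^{i-i'}y \in X_i\cap N=0$. If $j=i-i'$, then $x \in F$. Otherwise $F=0$ and $\gamma^{j-i+i'}$ fixes $x$ modulo $R$.

In all remaining cases $n=0$. Indeed, if $W=E^I$ and $W'=E^{I'}$, then some coordinate lies outside $I\cup I'$. Otherwise a suitable coordinate shows that $n \in X_i\cap N$ for some $i$. So $x=y \in W\cap W'$. If $j=0$, then $x \in F$. Otherwise $F=0$ and $\gamma^j$ fixes $x$ modulo $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:form}]
Fix a Hermitian form $q'$ on $V'$ which is positive definite at both places. For $\alpha=(\alpha_1,\alpha_2,\alpha_3)$, let $q_\alpha$ be the form for which $P,R,V'$ are mutually orthogonal, whose restriction to $V'$ is $\alpha_3q'$, and for which
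\begin{align*}
\text{Case A:}&\quad \ip{p_1,p_1}=\alpha_1,\quad \ip{p_0,p_2}=-\alpha_1,\quad \ip{p_2,p_2}=-\alpha_2,\\
\text{Case B:}&\quad \ip{p_+,p_-}=-\alpha_1,\quad \ip{r_+,r_-}=-\alpha_2.
\end{align*}
All other products of basis vectors of $P\oplus R$ are zero, apart from those given by symmetry. These forms are $\gamma$-invariant.

The required properties at each place are open conditions on $\alpha \in \Rb^3$. For (3), this is because it asserts that $\ip{x,Ay} \neq 0$ for all isotropic $x,y$ with $\abs{x}=\abs{y}=1$ and all $A$ in the compact set
$$
\overline{\left\{\gamma^j/\norm{\gamma^j} : F(W,j,W')=0\right\}}.
$$
Since $K$ is dense in $\Rb\times\Rb$, it suffices to find one suitable real parameter at each place and then to choose $\alpha \in (K^\times)^3$ close to both. The two real forms are allowed to be degenerate. Note that $Z\cap N=0$ for every $Z \in \Ac$.

At the second place take $(0,-1,1)$ in Case A and $(0,0,1)$ in Case B. The form is positive semidefinite with radical $N^{(2)}$. So it is positive definite on each $Z^{(2)}$.

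At the first place take $(1,1,\epsilon)$ in Case A and $(1,0,\epsilon)$ in Case B, with $\epsilon>0$ small. Nearby parameters with non-zero entries satisfy (1). We omit the superscripts again. The radical of the form is $R$, and the induced form on $V/R$ has exactly one negative direction.

The $P$-component of the first spanning vector of $X$ is negative. So every $Z \in \Ac$ contains a vector with negative $P$-component and zero $R$-component, and this vector is negative when $\epsilon$ is small. Since $Z\cap R=0$, this gives (2).

In (4), the form is positive definite on $Z^\perp/R$. By Lemma~\ref{lem:position}, $w$ and $w'$ are not proportional modulo $R$. So $\abs{\ip{w,w'}}<1$, and compactness gives the uniform bound.

It remains to check (3). Suppose that $\ip{x,\gamma^jy}=0$ with $x,y \neq 0$. After rescaling $y$ we have $x-\gamma^jy \in R$. By Lemma~\ref{lem:position}, a non-trivial power of $\gamma$ fixes the isotropic vector $x$ in $V/R$. In Case B there is no such vector. In Case A it must be a multiple of $p_0 \in N$, which is impossible since $W\cap N=0$.

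Finally, let $A$ be a limit of $\gamma^j/\norm{\gamma^j}$ as $j \to \pm\infty$. Then $\ip{x,Ay}$ is a non-zero real multiple of $\ip{x,p_0}\ip{p_0,y}$ in Case A and of $\ip{x,p_\pm}\ip{p_\mp,y}$ in Case B. The vectors $p_0,p_\pm$ are isotropic and lie in $N$. So they are not proportional to $x$ or $y$ modulo $R$, and these products are non-zero.
\end{proof}

This form is fixed for the remainder of the paper. Since $(\gamma-\id)V \subset E$, we have $\gamma \in \Gsf_E(\Qb)$. For each $Z \in \Ac$, fix $e_Z \in Z^{(1)}$ with $\ip{e_Z,e_Z}=-1$. When the zero subspace is considered inside a block $W$, we use the convention $e_0:=e_W$ and $Y_0:=\{[e_W]\}$.

\section{Separating double cosets}\label{sec:separation}

In this section we choose the lattices. For a subgroup $\Lambda \leq \Gsf(\Qb)$, write $\Lambda_Z:=\Lambda\cap\Gsf_Z$.

\begin{proposition}\label{prop:separation}
For every $T>0$ there is a torsion-free arithmetic subgroup $\Lambda \leq \Gsf(\Qb)$ such that:
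\begin{enumerate}
\item $\Lambda$ and $\gamma$ preserve a common $\Zb$-lattice in $V$.
\item $\gamma\Lambda_{X_i}\gamma^{-1}=\Lambda_{X_{i+1}}$ for $0 \leq i<s$.
\item If $Z,Z' \in \Ac\cup\{0\}$ lie in a block $W$, $g \in \Lambda_W$, and $\dist(Y_Z,gY_{Z'}) \leq T$, then $g \in \Lambda_Z\Lambda_{Z'}$.
\end{enumerate}
\end{proposition}

Throughout the section, $(Z,Z')$ is one of the finitely many pairs appearing in (3). We first factor elements over $\Qb$, then over each $\Qb_p$, and then combine the factorizations.

\begin{lemma}\label{lem:closed}
The set $\Vc:=\Gsf_Z\Gsf_{Z'}$ is Zariski-closed in $\Gsf$, and $\Vc(\Qb)=\Gsf_Z(\Qb)\Gsf_{Z'}(\Qb)$.
\end{lemma}

\begin{proof}
Let $M:=Z^\perp\cap(Z+Z')$. Every $g \in \Gsf_Z\Gsf_{Z'}$ satisfies the closed conditions
$$
g \in \Gsf_{Z+Z'} \quad\text{and}\quad (g^{-1}-\id)M \subset Z'.
$$
Conversely, suppose that $g$ is a point over $\Qb$ or $\overline{\Qb}$ satisfying them. The orthogonal projection $\pi$ onto $Z'$ is injective on $M$, and $\pi(M)$ is non-degenerate. For $x \in M$, the vectors $x$ and $g^{-1}x$ have the same component in $Z'^\perp$. So $\pi(x) \mapsto \pi(g^{-1}x)$ is an isometric embedding $\pi(M) \to Z'$. By Witt's theorem it extends to an element $b$ of $\Gsf_{Z'}$ defined over the same field. Then $b=g^{-1}$ on $M$, and hence $gb \in \Gsf_Z$.
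\end{proof}

\begin{lemma}\label{lem:lattice}
There is a $\Zb$-lattice $\mL \subset \gL$ such that:
\begin{enumerate}
\item $\Ad(\gamma)(\mL\cap\gL_{X_i})=\mL\cap\gL_{X_{i+1}}$ for $0 \leq i<s$.
\item For each pair $(Z,Z')$, some $\Zb$-basis of $\mL$ contains a basis of $\gL_Z$ and a basis of $\gL_{Z'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a right $D$-vector space $U$, let $\bar U$ be the conjugate left vector space. Let $\Tc^\pm(U)$ be the eigenspaces of the involution $x\otimes\bar y \mapsto y\otimes\bar x$ on $U\otimes_D\bar U$. The map $x\otimes\bar y \mapsto xy^*$ identifies $\Tc^-(Z)$ with $\gL_Z$, equivariantly with respect to isometries.

Write $V=E\otimes_{\Qb}\Qb^9$. Both $V$ and the members of $\Ac$ have the form $U\otimes Q$, where $U \in \{E,X_0,\dots,X_s\}$ and $Q \subset \Qb^9$ is a coordinate subspace or the diagonal line. Moreover,
$$
\Tc^-(U\otimes Q)=\left(\Tc^-(U)\otimes\Sym^2Q\right)\oplus\left(\Tc^+(U)\otimes{\textstyle\bigwedge^2}Q\right).
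$$

The subspaces $X_i\otimes_D\bar X_i$ for $0 \leq i \leq s$ are linearly independent. Indeed, by~\eqref{eq:sum} the first $s$ are independent, and the projection to $X_0\otimes_D\bar X_1$ kills them and is injective on the last one. So, given lattices $\mathfrak n_0^\pm \subset \Tc^\pm(X_0)$, there are lattices $\mathfrak n^\pm \subset \Tc^\pm(E)$ which contain $\bigoplus_{i=0}^s\gamma^i\mathfrak n_0^\pm$ as a direct summand. Let $\mathfrak s$ and $\mathfrak a$ be the lattices of symmetric and antisymmetric integer $9\times9$ matrices, and put
$$
\mL:=(\mathfrak n^-\otimes\mathfrak s)\oplus(\mathfrak n^+\otimes\mathfrak a).
$$
If $J$ is the matrix all of whose entries are $1$, then $\mL\cap\gL_{X_i}=\gamma^i\mathfrak n_0^-\otimes J$. This proves (1).

For (2), take tensor products of bases. In $\mathfrak n^\pm$, use a basis containing bases of all the $\gamma^i\mathfrak n_0^\pm$. In $\mathfrak s$ and $\mathfrak a$, use the standard bases, with one change when the diagonal line occurs. In that case replace by $J$ a diagonal basis matrix whose index lies outside the proper coordinate subspace involved, if there is one.
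\end{proof}

The eigenvalues of $\gamma$ are algebraic units, so $\gamma$ preserves a $\Zb$-lattice $L \subset V$. Let $\Gsf(\Zb_p)$ denote the stabilizer of $L\otimes\Zb_p$. Given a finite non-empty set $S$ of primes and an integer $n$, define
$$
\Kc_p:=\exp(p^n\mL\otimes\Zb_p) \ \text{ for } p \in S, \qquad \Kc_p:=\Gsf(\Zb_p) \ \text{ for } p \notin S.
$$
For $p \in S$ and $n$ large, the Campbell--Hausdorff formula shows that $\Kc_p$ is a torsion-free open subgroup of $\Gsf(\Zb_p)$.

\begin{lemma}\label{lem:local}
There is a set $S$ such that, for all sufficiently large $n$, all primes $p$, and all pairs $(Z,Z')$,
$$
\Kc_p\cap\Vc=(\Kc_p\cap\Gsf_Z)(\Kc_p\cap\Gsf_{Z'}).
$$
\end{lemma}

\begin{proof}
The variety $\Vc$ is a closed orbit of $\Gsf_Z\times\Gsf_{Z'}$, so it is smooth. The multiplication map $\Gsf_Z\times\Gsf_{Z'} \to \Vc$ is a torsor under the connected group $\Gsf_{Z\cap Z'}$. After inverting a finite non-empty set $S$ of primes, the same holds for the integral models defined by $L$, and the structure group is smooth with connected fibers. For $p \notin S$, Lang's theorem and Hensel's lemma then show that the map is surjective on $\Zb_p$-points.

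Now let $p \in S$, and give $\gL\otimes\Qb_p$ the norm with unit ball $\mL\otimes\Zb_p$. Take a basis as in Lemma~\ref{lem:lattice}(2), and let $\mathfrak c$ be spanned by the basis vectors in $\gL_{Z'}\smallsetminus\gL_Z$. By the inverse function theorem, $(A,B) \mapsto e^Ae^B$ is a homeomorphism from a neighborhood of $0$ in $(\gL_Z\oplus\mathfrak c)\otimes\Qb_p$ to a neighborhood of $\id$ in $\Vc(\Qb_p)$. Since $\log(e^Ae^B)=A+B+O(\abs{A}\abs{B})$, we have
$$
\abs{\log(e^Ae^B)}=\abs{A+B}=\max\{\abs{A},\abs{B}\}
$$
near $0$. So when $n$ is large, $e^Ae^B \in \Kc_p$ implies that $e^A,e^B \in \Kc_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:separation}]
Let $\Lambda$ consist of the elements of $\Gsf(\Qb)$ which lie in every $\Kc_p$, where $n$ is large. Part (1) is clear. Part (2) follows from Lemma~\ref{lem:lattice}(1), because $\Kc_p\cap\Gsf_{X_i}=\exp(p^n(\mL\cap\gL_{X_i})\otimes\Zb_p)$ for $p \in S$.

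For (3), let $\Lambda^0$ be the stabilizer of $L$ in $\Gsf(\Qb)$. By cocompactness, the elements $g \in \Lambda^0_W$ with $\dist(Y_Z,gY_{Z'}) \leq T$ form finitely many double cosets $\Lambda^0_Zg'\Lambda^0_{Z'}$. Fix $p \in S$. If $g' \notin \Vc$, then the compact set $\Gsf_Z(\Zb_p)g'\Gsf_{Z'}(\Zb_p)$ does not contain $\id$. So it is disjoint from $\Kc_p$ when $n$ is large. Thus, for large $n$, every $g$ as in (3) lies in $\Vc$.

Write $g=ab$ using Lemma~\ref{lem:closed}, and write $g=a_pb_p$ for each $p$ using Lemma~\ref{lem:local}. Let $\Hsf:=\Gsf_{Z\cap Z'}$. Then $a^{-1}a_p=bb_p^{-1}$ lies in $\Hsf(\Qb_p)$, and it lies in $\Kc_p$ for almost all $p$. The subspace $Z\cap Z'$ is zero or admissible. So by strong approximation there is $h \in \Hsf(\Qb)$ with $h \in a^{-1}a_p\Kc_p$ for all $p$. Then $ah \in \Lambda_Z$, and hence $h^{-1}b=(ah)^{-1}g \in \Lambda_{Z'}$.
\end{proof}

\section{Singular values along reduced words}\label{sec:products}

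Given $T$, let $\Lambda$ be as in Proposition~\ref{prop:separation}. Let $\Gamma_0 \leq \Lambda$ be generated by the groups $\Lambda_W$, where $W$ is a block. Then define
$$
\Gamma:=\ip{\Gamma_0,\ t \ \middle|\ tht^{-1}=\gamma h\gamma^{-1} \text{ for } h \in \Lambda_{X_i},\ 0 \leq i<s}.
$$
There is a homomorphism $\iota\colon\Gamma \to \Gsf(\Qb)$ which is the identity on $\Gamma_0$ and sends $t$ to $\gamma$. Let $\rho_1\colon\Gamma \to \Gsf^{(1)}$ be the resulting action on $V^{(1)}$.

In this section and the next we work at the first place and omit the superscript on subspaces. We take $\abs{\cdot}$ to come from a positive definite quaternionic Hermitian form. The singular values of elements of $\Gsf^{(1)}$, viewed as real matrices, then occur in groups of four. In Case A we fix a negative line $o$ spanned by a real combination of $p_0,p_1,p_2$, and choose the norm so that $\log\norm{g}=\dist(o,go)$.

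\subsection{Reduced words}
A \emph{word} for $g \in \Gamma$ is an expression
$$
g=t^{j_0}g_1t^{j_1}\cdots g_kt^{j_k}
$$
together with blocks $W_i$ such that $g_i \in \Lambda_{W_i}$. It is \emph{$t$-free} if every $j_i$ is zero. The \emph{faces} of the word are $Z_1^-:=0$, $Z_k^+:=0$, and
$$
Z_i^+:=F(W_i,j_i,W_{i+1}) \subset W_i, \qquad Z_{i+1}^-:=\gamma^{-j_i}Z_i^+ \subset W_{i+1} \qquad (1 \leq i<k).
$$
The word is \emph{reduced} if $g_i \notin \Lambda_{Z_i^-}\Lambda_{Z_i^+}$ for all $i$. In this case Proposition~\ref{prop:separation} gives
$$
d_i:=\dist\big(Y_{Z_i^-},\,g_iY_{Z_i^+}\big)>T.
$$

In $\Gamma$ we have $t^{-j_i}\Lambda_{Z_i^+}t^{j_i}=\Lambda_{Z_{i+1}^-}$. So a letter $g_i \in \Lambda_{Z_i^-}\Lambda_{Z_i^+}$ can be absorbed into its neighbors. Thus a word for $g$ with $k$ minimal is reduced. The same is true of a word with $k$ minimal among the $t$-free words for an element of $\Gamma_0$.

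Each letter of a reduced word splits into a motion along the incoming face, a segment between the two faces, and a motion along the outgoing face. The next lemma says that the middle piece is close to a map of rank one. Until $T$ is fixed below, all constants are independent of $T$ and $\Lambda$.

\begin{lemma}\label{lem:letter}
Suppose that $Z,Z' \in \Ac\cup\{0\}$ lie in a block $W$, $g \in \Gsf_W^{(1)}$, and $d:=\dist(Y_Z,gY_{Z'})>0$. Then $g=uhu'$, where $u \in \Gsf_Z^{(1)}$, $u' \in \Gsf_{Z'}^{(1)}$, and
$$
h(v)=xa\ip{y,v}+O(\abs{v}), \qquad \abs{a}=\tfrac12e^d.
$$
Here $x=e_Z+w$ and $y=e_{Z'}+w'$ for some $w,w' \in W$ with $\ip{w,w}=\ip{w',w'}=1$. The vector $w$ is orthogonal to $Z$ and $e_Z$, and $w'$ is orthogonal to $Z'$ and $e_{Z'}$.
\end{lemma}

\begin{proof}
Choose $u,u'$ so that, for $h:=u^{-1}gu'^{-1}$, the shortest segment from $Y_Z$ to $hY_{Z'}$ joins $[e_Z]$ to $h[e_{Z'}]$. This segment is orthogonal to both subspaces. So there are $w,w'$ as in the statement and a unit quaternion $\alpha$ with
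$$
he_{Z'}=(e_Z\cosh d+w\sinh d)\alpha, \qquad h^{-1}e_Z=(e_{Z'}\cosh d+w'\sinh d)\bar\alpha.
$$
It follows that $hw'=-(e_Z\sinh d+w\cosh d)\alpha$. So the formula holds on the span of $e_{Z'}$ and $w'$, with $a=-\frac12e^d\alpha$.

The functional $\ip{y,\cdot}$ vanishes on the orthogonal complement of this span, and $h$ is uniformly bounded there. Indeed, $h$ is the identity on $W^\perp$. It maps the rest of the complement isometrically from the definite space $W\cap e_{Z'}^\perp$ into the definite space $W\cap e_Z^\perp$.
\end{proof}

Consider a reduced word with $k \geq 1$. Apply the lemma to write $g_i=u_ih_iu_i'$, with associated data $x_i,a_i,y_i$. The vectors $x_i,y_i$ are isotropic and lie in a fixed compact subset of $V\smallsetminus\{0\}$. Since $u_1=u_k'=\id$, we obtain
\begin{equation}\label{eq:factor}
\rho_1(g)=\kappa_0h_1\kappa_1\cdots h_k\kappa_k,
\end{equation}
where $\kappa_0:=\gamma^{j_0}$, $\kappa_k:=\gamma^{j_k}$, and $\kappa_i:=u_i'\gamma^{j_i}u_{i+1}$ for $0<i<k$. The \emph{length} of a factor is the logarithm of its norm, which is non-negative. Let $\ell$ be the sum of the lengths of all the factors in~\eqref{eq:factor}.

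\subsection{The product estimate}

\begin{proposition}\label{prop:product}
There is $C_0 \geq 1$ such that, if $T$ is sufficiently large, then for every reduced word with $k \geq 1$:
\begin{enumerate}
\item $\abs{\log\norm{h_i}-d_i} \leq C_0$ for all $i$.
\item If $A$ is a product of consecutive factors of~\eqref{eq:factor} with total length $\ell'$, and $m$ of these factors are among the $h_i$, then $\log\norm{A} \geq \ell'-C_0m$.
\item If the word is $t$-free, then $\log\frac{\mu_4}{\mu_5}(\rho_1(g)) \geq \ell-C_0k$.
\end{enumerate}
\end{proposition}

The main point is that no cancellation occurs across a factor $\kappa_i$, however long it is.

\begin{lemma}\label{lem:corner}
There is $c_1>0$ such that $\abs{\ip{y_i,\kappa_ix_{i+1}}} \geq c_1\norm{\kappa_i}$ for $0<i<k$. The same holds for $i=0$ and $i=k$, with suitable uniformly bounded vectors $y_0$ and $x_{k+1}$.
\end{lemma}

\begin{proof}
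Let $0<i<k$ and $Z:=Z_i^+$. If $Z=0$, then $\kappa_i=\gamma^{j_i}$ and Proposition~\ref{prop:form}(3) applies.

Suppose that $Z \neq 0$, so that $\abs{j_i} \leq s$. Write $y_i=e_Z+w'$ and $x_{i+1}=e+w$, where $e:=e_{Z_{i+1}^-}$. Then $\kappa_ie \in Z$ and $\kappa_iw=\gamma^{j_i}w \in Z^\perp$. Hence
$$
\ip{y_i,\kappa_ix_{i+1}}=\ip{e_Z,\kappa_ie}+\ip{w',\gamma^{j_i}w}.
$$
The modulus of the first term is $\cosh\dist([e_Z],[\kappa_ie]) \geq 1$. It is comparable to $\norm{\kappa_i}$, because $\kappa_i \in \Gsf_Z^{(1)}\gamma^{j_i}$. The modulus of the second term is at most $1-c$ by Proposition~\ref{prop:form}(4). So the modulus of the sum is at least $c$ times that of the first term.

For $i=0$, take $y_0:=x_1$ if $j_0 \neq 0$ and use that $F(W_1,j_0,W_1)=0$. If $j_0=0$, take $y_0:=e_{W_1}$. The case $i=k$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
Part (1) follows from Lemma~\ref{lem:letter}.

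We prove (2) first for the whole product. Fix $\eta>0$ so small that
\begin{equation}\label{eq:cone}
\abs{\ip{y_i,\kappa_i(x_{i+1}b+v)}} \geq \tfrac{c_1}{2}\norm{\kappa_i}\abs{b}
\end{equation}
for every quaternion $b$ and every vector $v$ with $\abs{v} \leq \eta\abs{b}$. For such $b$ and $v$, Lemma~\ref{lem:letter} gives
$$
h_i\kappa_i(x_{i+1}b+v)=x_ib'+v', \qquad \abs{b'} \geq \tfrac{c_1}{4}e^{d_i}\norm{\kappa_i}\abs{b}, \qquad \abs{v'} \lesssim \norm{\kappa_i}\abs{b}.
$$
Since $d_i>T$, we have $\abs{v'} \leq \eta\abs{b'}$ when $T$ is large. So we can start from $x_{k+1}$, apply this for $i=k,\dots,1$, and finish with~\eqref{eq:cone} for $i=0$. This yields
$$
\norm{\rho_1(g)} \gtrsim \abs{\ip{y_0,\rho_1(g)x_{k+1}}} \geq \frac{c_1}{2}\Big(\frac{c_1}{4}\Big)^k\prod_{i=1}^ke^{d_i}\prod_{i=0}^k\norm{\kappa_i}.
$$
The same argument applies to any product of consecutive factors. If the product begins or ends with some $h_i$, add an identity factor at that end and use $e_{Z_i^\mp}$ as the auxiliary vector.

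For (3), each factor $A$ of a $t$-free word lies in $\Gsf_Z^{(1)}$ for some $Z \in \Ac$. So $\mu_5(A)$ is uniformly bounded. The function $\mu_1\mu_5=\norm{\wedge^8(\cdot)}^{1/4}$ is submultiplicative, and hence $\log(\mu_1\mu_5)(\rho_1(g)) \leq \ell+O(k)$. Since $\mu_4/\mu_5=\mu_1^2/(\mu_1\mu_5)$, part (3) follows from part (2) after increasing $C_0$.
\end{proof}

We now fix $T \geq 4C_0$ large enough for Proposition~\ref{prop:product}. This fixes $\Lambda$ and $\Gamma$, and constants may depend on them from here on. Every $h_i$ has length at least $3C_0$, so
\begin{equation}\label{eq:half}
\log\norm{\rho_1(g)} \geq \ell-C_0k \geq \ell/2 \geq k.
\end{equation}

\begin{corollary}\label{cor:length}
Let $\abs{g_i}$ denote word length in $\Lambda_{W_i}$. Every $g \in \Gamma$ has a reduced word with
\begin{equation}\label{eq:length}
k+\sum_{i=1}^k\abs{g_i}+\sum_{i=0}^k\log\norm{\gamma^{j_i}} \lesssim \log\norm{\rho_1(g)}.
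\end{equation}
This estimate also holds for every reduced word whose faces are all zero. Moreover, $\rho_1|_{\Gamma_0}$ is $\Psf_4$-Anosov.
\end{corollary}

\begin{proof}
Start with any reduced word for $g$. We may assume that $k \geq 1$. By cocompactness, there are $b_i \in \Lambda_{Z_i^+}$ such that the elements $u_i'b_i^{-1}$ are uniformly bounded. Move $b_i$ from the end of $g_i$, past $t^{j_i}$, to the beginning of $g_{i+1}$. The word remains reduced and the factors in~\eqref{eq:factor} are unchanged. If all the faces are zero, then the word itself is unchanged.

Now the $u_i'$ are bounded, so $\norm{u_{i+1}} \lesssim \norm{\kappa_i}$. By the \v{S}varc--Milnor lemma,
$$
\abs{g_i} \lesssim 1+\log\norm{g_i} \lesssim \log\norm{h_i}+\log\norm{\kappa_{i-1}}.
$$
Also, for each $i$, either $\kappa_i=\gamma^{j_i}$ or $\abs{j_i} \leq s$. So the left side of~\eqref{eq:length} is $\lesssim \ell$, and~\eqref{eq:half} gives the estimate. For the last assertion, apply the same argument to $t$-free words and use Proposition~\ref{prop:product}(3).
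\end{proof}

\section{The geometry of the groups}\label{sec:geometry}

In this section we establish the following.

\begin{theorem}\label{thm:geometry}
The group $\Gamma$ is torsion-free and word-hyperbolic, and $\rho_1$ is discrete and faithful. Moreover:
\begin{enumerate}
\item In Case A, $\rho_1(\Gamma) \leq \Sp(35,1)$ is geometrically finite.
\item In Case B, $\rho_1$ is a quasi-isometric embedding.
\end{enumerate}
\end{theorem}

Faithfulness follows from~\eqref{eq:half}, since $\gamma$ has infinite order. Discreteness follows from~\eqref{eq:length}, since $\norm{\gamma^j} \to \infty$ as $\abs{j} \to \infty$. In Case B we have $\abs{j} \lesssim \log\norm{\gamma^j}$, so~\eqref{eq:length} also proves (2).

\subsection{Hyperbolicity}
By Corollary~\ref{cor:length} and Theorem~\ref{thm:anosov}, the group $\Gamma_0$ is word-hyperbolic. Let $\Delta \leq \Gamma_0$ be generated by $\Lambda_{X_0},\dots,\Lambda_{X_s}$.

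\begin{lemma}\label{lem:free}
$\Delta=\Lambda_{X_0}*\dots*\Lambda_{X_s}$, and $\Delta$ is undistorted in $\Gamma_0$.
\end{lemma}

\begin{proof}
A normal form in the free product is a $t$-free word whose blocks are among the $X_i$. Its faces are zero by~\eqref{eq:planes}, so it is reduced. Both claims now follow from~\eqref{eq:length}, since $\log\norm{\rho_1(g)}$ is at most a constant times the word length of $g$ in $\Gamma_0$.
\end{proof}

\begin{lemma}\label{lem:malnormal}
$\Delta$ is malnormal in $\Gamma_0$.
\end{lemma}

\begin{proof}
Let $g \in \Gamma_0\smallsetminus\Delta$. Since $\Gamma_0$ is torsion-free, it suffices to show that only finitely many $\delta \in \Delta$ satisfy $\delta g\delta'=g$ for some $\delta' \in \Delta$. We may assume that $g=g_1\cdots g_k$ is a $t$-free word with $k \geq 1$ minimal over the double coset $\Delta g\Delta$. In particular, this word is reduced, and neither $W_1$ nor $W_k$ is one of the $X_i$.

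Write $\delta$ in normal form. If $W_1=B_i$ and the last letter of $\delta$ lies in $\Lambda_{X_i}$, call that letter $a$. Otherwise let $a:=\id$. Define $b$ in the same way using $W_k$ and the first letter of $\delta'$. Then
$$
g=\delta g\delta'=\delta_1\cdots\delta_m\,(ag_1)\,g_2\cdots g_{k-1}\,(g_kb)\,\delta_1'\cdots\delta_{m'}',
$$
where the middle part is the single letter $ag_1b$ if $k=1$.

The plane $X_i$ meets every block other than $X_i$ and $B_i$ trivially. So all the faces adjacent to the letters $\delta_r$ and $\delta_r'$ are zero. By the minimality of $k$, the middle part is a reduced word for $agb$. Hence the whole word is reduced.

By~\eqref{eq:half}, the number of letters and all the associated distances are bounded in terms of $g$. So there are finitely many possibilities for $\delta_1\cdots\delta_m$.

It remains to bound $a$ when $W_1=B_i$. Let $Z:=Z_1^+$ if $k \geq 2$, and let $Z:=X_i$ if $k=1$. Since the distance associated to the letter containing $g_1$ is bounded, the point $a^{-1}[e_{W_1}]$ is within a bounded distance of $g_1Y_Z$. It is also at a fixed distance from $Y_{X_i}$. By minimality $g_1 \notin \Lambda_{X_i}\Lambda_Z$, so $\dist(Y_{X_i},g_1Y_Z)>T$. Therefore $a^{-1}[e_{W_1}]$ lies in a bounded set, and there are finitely many possibilities for $a$.
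\end{proof}

Embed $\Delta$ in the hyperbolic group $\Lambda_{X_0}*\ip{t}$ by sending $\gamma^ih\gamma^{-i}$ to $t^iht^{-i}$ for $h \in \Lambda_{X_0}$ and $0 \leq i \leq s$. Normal forms show that this map is injective with undistorted image. By the definition of $\Gamma$,
\begin{equation}\label{eq:amalgam}
\Gamma=\Gamma_0*_\Delta\big(\Lambda_{X_0}*\ip{t}\big).
\end{equation}
So $\Gamma$ is torsion-free, and it is word-hyperbolic by Theorem~\ref{thm:BF}.

\subsection{Geometric finiteness in Case A}
Let $Y$ be the quaternionic hyperbolic space of $V^{(1)}$. The real span of $p_0,p_1,p_2$ determines a totally geodesic $\gamma$-invariant hyperbolic plane in $Y$ containing $o$. Let $\mathcal H$ be the closed horodisk in this plane which is centered at $[p_0]$ and has $o$ on its boundary.

\begin{lemma}\label{lem:hull}
The segments $[o,\rho_1(g)o]$, for $g \in \Gamma$, lie in a uniformly bounded neighborhood of $\rho_1(\Gamma)\mathcal H$.
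\end{lemma}

\begin{proof}
This is clear for $g \in \ip{t}$. Otherwise take a reduced word for $g$. Join the images of $o$ under the successive partial products of~\eqref{eq:factor} by geodesic segments. The lengths of these segments are the lengths of the factors.

A subpath of length $l$ meets at most $2+l/(3C_0)$ of the segments corresponding to the $h_i$. By Proposition~\ref{prop:product}(2) and the triangle inequality, its endpoints are at distance at least $\frac23l-2C_0$. So the path is a uniform quasi-geodesic, and by the Morse lemma it suffices to locate each of its segments.

If $\kappa_i=\gamma^{j_i}$, then the segment corresponding to $\kappa_i$ is a $\Gamma$-translate of $[o,\gamma^{j_i}o] \subset \mathcal H$, provided that the adjacent face is zero. Any other segment has endpoints $\rho_1(g')vo$ and $\rho_1(g')v'o$, where $g' \in \Gamma$ and one of the following holds:
\begin{itemize}
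\item $v=u_i$ and $v'=u_ih_i$, in which case let $Z:=W_i$;
\item $v=u_i'^{-1}$ and $v'=\gamma^{j_i}u_{i+1}$ with $\abs{j_i} \leq s$, in which case let $Z:=Z_i^+ \neq 0$.
\end{itemize}
Both endpoints are uniformly close to $\rho_1(g')Y_Z$. By convexity, so is the whole segment. Since $\Lambda_Z$ acts cocompactly on $Y_Z$, the segment is uniformly close to $\rho_1(\Gamma)o$.
\end{proof}

By Lemma~\ref{lem:hull} and Theorem~\ref{thm:bowditch}, the convex hull of the limit set lies in a bounded neighborhood of $\rho_1(\Gamma)\mathcal H$. Let $a_\theta$ be the translation by $\theta$ along the geodesic from $o$ to $[p_0]$. Modulo $\Gamma$, every point of the convex hull has the form $\exp(r\nu)a_\theta vo$, where $r \in [0,1]$, $\theta \geq 0$, and $v$ lies in a fixed compact subset of $\Gsf^{(1)}$.

Since $a_\theta^{-1}\gamma a_\theta=\exp(e^{-\theta}\nu)$, the displacement of such a point under $\gamma$ tends to zero uniformly as $\theta \to \infty$. So the thick part of the convex core is compact, and $\rho_1(\Gamma)$ is geometrically finite. This finishes the proof of Theorem~\ref{thm:geometry}.

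\section{Rigidity}\label{sec:rigidity}

We now show that on the conjugates $t^j\Lambda_{X_0}t^{-j}$, every representation is given by a single algebraic formula which does not depend on $j$.

\begin{theorem}\label{thm:rigidity}
Suppose that $\Gamma' \leq \Gamma$ has finite index and $\rho\colon\Gamma' \to \GL(d,\Cb)$ is a representation. Then there exist an algebraic representation $\tau\colon\Gsf_E(\Cb) \to \GL(d,\Cb)$ and a finite-index subgroup $\Lambda' \leq \Lambda_{X_0}$ such that: if $h \in \Lambda'$ and $j \in \Zb$, then $t^jht^{-j} \in \Gamma'$ and
$$
\rho(t^jht^{-j})=\tau(\gamma^jh\gamma^{-j}).
$$
\end{theorem}

The subspace $E$ is not admissible, and $\Gamma$ contains no lattice of $\Gsf_E$. The blocks were chosen to make up for this.

\begin{lemma}\label{lem:generate}
The subalgebras $\gL_{X_0},\dots,\gL_{X_{s-1}}$ generate $\gL_E$.
\end{lemma}

\begin{proof}
Let $x \in X_i$ and $y \in X_{i'}$ with $i \neq i'$. If $a,b \in D$ are imaginary, then $(xa)x^* \in \gL_{X_i}$, $(yb)y^* \in \gL_{X_{i'}}$, and
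$$
[(xa)x^*,(yb)y^*]=(xz)y^*-y(xz)^*, \qquad z:=a\ip{x,y}b.
$$
If $\ip{x,y} \neq 0$, these elements $z$ span $D$. So the generated algebra contains $xy^*-yx^*$. By Proposition~\ref{prop:form}(3), the planes $X_i$ and $X_{i'}$ are not orthogonal, so such pairs $(x,y)$ are Zariski-dense. Thus the same holds for all $x \in X_i$ and $y \in X_{i'}$, and~\eqref{eq:sum} gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
In the first three steps we assume that $\Gamma'=\Gamma$.

For each block $W$ of the form $E^I$ or $B_i$, Theorem~\ref{thm:superrigid} gives an algebraic representation $\tau_W$ of $\Gsf_W$ which agrees with $\rho$ on a finite-index subgroup of $\Lambda_W$. We use the same symbol for its differential. By Zariski density,
\begin{equation}\label{eq:agree}
\tau_W=\tau_{W'} \text{ on } \gL_Z \quad\text{whenever } Z \in \Ac \text{ and } Z \subset W\cap W'.
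\end{equation}

\smallskip
\noindent\textbf{Step 1: Gluing the blocks $E^I$.}
For $1 \leq a \leq b \leq 9$, let $\gL^{ab}$ be spanned by the maps $xy^*-yx^*$ with $x \in E^{\{a\}}$ and $y \in E^{\{b\}}$. Then
$$
\gL=\bigoplus_{a \leq b}\gL^{ab} \qquad\text{and}\qquad \gL_{E^I}=\bigoplus_{a \leq b,\ a,b \in I}\gL^{ab}.
$$
Define a linear map $\tau\colon\gL \to \mathfrak{gl}(d,\Cb)$ by setting $\tau:=\tau_{E^I}$ on $\gL^{ab}$, for any four-element set $I$ containing $a$ and $b$. By~\eqref{eq:agree} the choice of $I$ does not matter. So $\tau$ extends every $\tau_{E^I}$.

Any two summands $\gL^{ab}$ and $\gL^{a'b'}$ lie in a common subalgebra $\gL_{E^I}$. Hence $\tau$ preserves brackets. Since $\Gsf$ is semisimple and simply connected, $\tau$ integrates to an algebraic representation of $\Gsf(\Cb)$.

\smallskip
\noindent\textbf{Step 2: Attaching the blocks $B_i$.}
The algebra $\gL_{B_i}$ is spanned by the subalgebras $\gL_{X_i^I}$ with $\abs{I}=4$. By~\eqref{eq:agree}, we have $\tau_{B_i}=\tau$ on each of them, and hence on all of $\gL_{B_i}$. Since $X_i \subset B_i$, it follows that $\rho=\tau$ on a finite-index subgroup of $\Lambda_{X_i}$ for each $0 \leq i \leq s$.

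\smallskip
\noindent\textbf{Step 3: The stable letter.}
Let $0 \leq i<s$. For $h$ in a finite-index subgroup of $\Lambda_{X_i}$, Step 2 and the defining relations of $\Gamma$ give
$$
\rho(t)\tau(h)\rho(t)^{-1}=\rho(\gamma h\gamma^{-1})=\tau(\gamma h\gamma^{-1}).
$$
By Zariski density, the outer terms agree for all $h \in \Gsf_{X_i}$. By Lemma~\ref{lem:generate}, they agree for all $h \in \Gsf_E$. Since $\gamma \in \Gsf_E$, we can iterate to get
$$
\rho(t)^j\tau(h)\rho(t)^{-j}=\tau(\gamma^jh\gamma^{-j})
$$
for all $h \in \Gsf_E$ and $j \in \Zb$. Together with Step 2, this proves the theorem when $\Gamma'=\Gamma$.

\smallskip
\noindent\textbf{Step 4: Finite-index subgroups.}
In general, apply the above to the representation of $\Gamma$ induced from $\rho$. Its restriction to $\Gamma'$ contains $\rho$ as a subrepresentation. Shrink $\Lambda'$ so that it lies in every conjugate of $\Gamma'$. Then the subspace carrying $\rho$ is invariant under $\tau(\gamma^j\Lambda'\gamma^{-j})$ for all $j$. By Zariski density and Lemma~\ref{lem:generate}, it is invariant under $\tau(\Gsf_E)$. Restricting $\tau$ to this subspace completes the proof.
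\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proofs}

Let $\Gamma_A$ and $\Gamma_B$ be the groups $\Gamma$ obtained in the two cases. The dimension of $V$ over $\Qb$ is $8\cdot36=288$ in Case A and $8\cdot54=432$ in Case B. The map $\iota$ is injective because $\rho_1$ is. So by Proposition~\ref{prop:separation}(1), it embeds $\Gamma_A$ in $\SL(288,\Zb)$ and $\Gamma_B$ in $\SL(432,\Zb)$.

Part (1) of both theorems now follows from Theorem~\ref{thm:geometry}. In Case A, a maximal parabolic subgroup is an infinite virtually nilpotent subgroup of a torsion-free hyperbolic group, so it is cyclic. In Case B, the representation on $V\otimes_{\Qb}\Rb=V^{(1)}\oplus V^{(2)}$ has $\rho_1$ as a summand.

For part (2), let $\Gamma' \leq \Gamma$ have finite index and let $\rho\colon\Gamma' \to \SL(d,\Cb)$ be a representation. Take $\tau$ and $\Lambda'$ as in Theorem~\ref{thm:rigidity}, and fix a non-trivial $h \in \Lambda'$. By~\eqref{eq:amalgam}, the elements $h$ and $t$ generate a free group of rank two. So their fixed points $h^\pm,t^\pm \in \partial\Gamma=\partial\Gamma'$ are four distinct points.

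\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
As $j \to \infty$, the sequences $t^{-j}$ and $ht^{-j}$ converge to the distinct boundary points $t^-$ and $h(t^-)$. So their Gromov product is bounded, and
$$
\abs{t^jht^{-j}} \geq 2\abs{t^j}-O(1)
$$
grows linearly in $j$. On the other hand, $\gamma$ is unipotent and $\tau$ is algebraic. So the entries of
$$
\rho(t^jht^{-j})=\tau(\gamma)^j\tau(h)\tau(\gamma)^{-j}
$$
are polynomials in $j$. Thus $\log\norm{\rho(t^jht^{-j})}=O(\log j)$, and $\rho$ is not a quasi-isometric embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(2)]
Suppose for a contradiction that $\rho$ is $\Psf_k$-Anosov, with boundary map $\xi$. We will extend part of $\xi$ to an equivariant map on the space $\mathcal F$ of isotropic lines in $E^{(1)}$, and then show that this extension is constant.

At the second place $h$ is elliptic. At the first place it is loxodromic in $\Gsf_{X_0}^{(1)}$, with attracting and repelling isotropic lines $x^\pm \subset X_0^{(1)}$. Let $A$ be the element of the Lie algebra of $\Gsf_E^{(1)}$ which acts by $\pm1$ on $x^\pm$ and by $0$ on $(x^+\oplus x^-)^\perp$. Then $h=\exp(lA)m$, where $l>0$ and $m \in \Gsf_E(\Rb)$ is an elliptic element commuting with $A$.

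Therefore $\xi(h^+)$ is the sum of the eigenspaces of $\tau(A)$ whose eigenvalues exceed some real number. Any such sum is preserved by $\Gsf_E^{(2)}$. It is also preserved by the parabolic subgroup of $\Gsf_E^{(1)}$ determined by $A$, which is the stabilizer $\mathsf Q$ of $x^+$. So there is a continuous equivariant map
$$
\Xi\colon\mathcal F=\Gsf_E^{(1)}/\mathsf Q \to \Gr_k(\Cb^d), \qquad \Xi(gx^+)=\tau(g)\xi(h^+),
$$
whose values are fixed by $\tau(\Gsf_E^{(2)})$. An element of $\Gsf_E^{(1)}$ which exchanges $x^+$ and $x^-$ conjugates $A$ to $-A$. Hence $\Xi(x^-)=\xi(h^-)$.

Applying Theorem~\ref{thm:rigidity} to $t^jh^{\pm1}t^{-j}$ and comparing attracting subspaces, we obtain
$$
\xi(t^j(h^\pm))=\tau(\gamma)^j\xi(h^\pm)=\Xi(\gamma^jx^\pm).
$$
As $j \to +\infty$, the left side converges to $\xi(t^+)$ for both signs. The lines $\gamma^jx^\pm$ converge to the projections of $x^\pm$ to the top eigenspace $\Span(p_+,r_+)$ of $\gamma$. These two projections are distinct, since $X_0$ projects isomorphically onto that eigenspace. So $\Xi$ is not injective.

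The stabilizer of $\Xi(x^+)$ therefore properly contains $\mathsf Q$. Since $\mathsf Q$ is a maximal parabolic subgroup of $\Gsf_E^{(1)} \cong \Sp(4,2)$, this stabilizer is the whole group and $\Xi$ is constant. Thus $\xi(h^+)=\xi(h^-)$, which contradicts the injectivity of $\xi$.
\end{proof}

\appendix

\section{The algebraic form of superrigidity}\label{app}

In this appendix we recall the argument, due to Margulis, which derives Theorem~\ref{thm:superrigid} from the following two statements about a lattice $\Lambda \leq \Sp(n,1)$ with $n \geq 2$.
\begin{enumerate}
\item[(a)] Every real representation of $\Lambda$ has the form $g \mapsto \tau_1(g)\kappa(g)$, where $\tau_1$ is a continuous representation of $\Sp(n,1)$ and $\kappa$ is a representation with relatively compact image which commutes with $\tau_1$. This follows from~\cite{Cor}, see~\cite[Th.\ 3.7]{FH}.
\item[(b)] Every representation of $\Lambda$ over a $p$-adic field has bounded image~\cite{GS}.
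\end{enumerate}

By (a) and Borel density, every complex representation of $\Lambda$ is completely reducible. So $H^1(\Lambda,\Ad\circ\rho)=0$ for every $\rho$. By Weil's rigidity theorem, $\rho$ is conjugate to a representation over a number field. By restriction of scalars and (b), it is a direct summand of an integral representation. By Zariski density, it then suffices to treat a representation $\rho\colon\Lambda \to \GL(d,\Zb)$.

Let $\Hsf \leq \Gsf_Z\times\GL(d)$ be the identity component of the Zariski closure of the graph of $\rho$. This is a $\Qb$-group which surjects onto $\Gsf_Z$. By (a), the kernel $\mathsf C$ of the projection has compact real points, so $\Hsf$ is reductive. Since $\Gsf_Z$ is semisimple and simply connected, $\Hsf \cong \Gsf_Z\times\mathsf C$ over $\Qb$.

A finite-index subgroup of the graph consists of integral points of $\Hsf$. Its projection to $\mathsf C(\Rb)$ is therefore discrete, and hence finite. On the kernel of this projection, $\rho$ agrees with the algebraic representation $\Gsf_Z \to \Hsf \to \GL(d)$.

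\end{document}
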